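\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate]{label=\textit{(\roman*)},leftmargin=*}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb R}
\newcommand{\Rd}{\R^d}
\newcommand{\Sd}{\mathbb S^{d-1}}
\newcommand{\de}{\,\mathrm d}
\newcommand{\av}[1]{\left\langle#1\right\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Sgn}{Sgn}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sg}{sg}

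\title[Sharp convergence of nonlocal geometric flows]{Sharp convergence of nonlocal geometric flows to anisotropic and crystalline mean curvature motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the curvature flow generated by an even, nonnegative interaction kernel, which may be a singular measure. We prove that the rescaled level-set flows converge uniformly if and only if the kernel has finite first moment. The limit is an anisotropic mean curvature motion, possibly crystalline. A power decay of the kernel yields an algebraic rate of convergence, valid for all times and across singularities. In this generality the rescaled curvatures of a ball may diverge. The proof relies instead on the almost monotonicity of a Gaussian integral of the distances from two evolving sets.
\end{abstract}

\maketitle

\section{Introduction}
In this paper we determine for which kernels the rescaled nonlocal curvature flows converge to a local motion, and we estimate the speed of the convergence.

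Let $d\ge2$. By a \emph{kernel} we mean a nonnegative, even Borel measure $\mu$ on $\Rd\setminus\{0\}$ such that
\begin{equation}\label{eq:levy}
[\mu]:=\int 1\wedge|z|\de\mu(z)<+\infty .
\end{equation}
The associated curvature of a set $E$ at $x\in\partial E$ is, formally,
\[
H_\mu(E,x):=\lim_{r\to0^+}\int_{|z|>r}(\chi_{E^c}-\chi_E)(x+z)\de\mu(z),
\]
and the motion with outer normal velocity $-H_\mu$ has the level-set equation
\begin{equation}\label{eq:nl}
\partial_tu+|\nabla u|\,H_\mu(\{u(t,\cdot)\ge u(t,x)\},x)=0 .
\end{equation}
Its local counterpart, for a seminorm $\sigma$ on $\Rd$ called the \emph{surface tension}, is
\begin{equation}\label{eq:loc}
\partial_tu=|\nabla u|\dive\big(\nabla\sigma(\nabla u)\big).
\end{equation}
Equations like \eqref{eq:nl} appear in dislocation dynamics \cite{AHLM} and as gradient flows of nonlocal perimeters. Their viscosity theory was developed in \cite{Sle,Imb,CMP15}.

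We are concerned with the rescaled kernels and the surface tension
\[
\mu_\ep(U):=\frac1\ep\,\mu\Big(\frac U\ep\Big),\qquad
\sigma_\mu(p):=\frac12\int|z\cdot p|\de\mu(z).
\]
Cesaroni and Pagliari \cite[Theorem 1.2]{CP} proved that the level-set flows of $\mu_\ep$ converge locally uniformly to that of $\sigma_\mu$ under the following hypotheses: $\mu$ has a density $K$ of class $W^{1,1}$ away from the origin; $K$ and $|z||\nabla K|$ obey several integral bounds on the regions between tangent paraboloids; and $K(z)\le m|z|^{-d-1-s}$ for $|z|\ge1$, with $s\in(0,1)$.

Other families of kernels have been treated as well. Da Lio, Forcadel, and Monneau \cite{DFM} dealt with the decay $|z|^{-d-1}$, which requires a logarithmic change of time. Cesaroni, De Luca, Novaga, and Ponsiglione \cite{CDNP} proved an abstract stability theorem and applied it to fractional flows; see also \cite{DKP}. Cygan, Grzywny, and Lenczewska \cite{CGL} needed no differentiability, but their kernels are products of a continuous angular function and a monotone radial one. These results are qualitative at the level of the flows. They all start from the convergence of the curvatures of smooth sets, which fails already for some integrable kernels with compact support, see Example \ref{ex:rough}.

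The motion \eqref{eq:loc} with a nonsmooth surface tension was constructed in \cite{CMP17,CMNP1,CMNP2} and, for crystalline ones, in \cite{GP}. It has been obtained as a limit of lattice schemes by Chambolle, De Gennaro, and Morini \cite{CDM}, and of Minkowski flows by Anastasi, Cagnetti, and Morini \cite{ACM}. Those two works concern approximations different from \eqref{eq:nl}, and they require the mobility to be compatible with the surface tension. The constant mobility in \eqref{eq:loc} is not compatible with a crystalline $\sigma$.

Our first result gives a meaning to both equations in full generality. Throughout the paper,
\begin{equation}\label{eq:datum}
u_0\colon\Rd\to\R\ \text{ is continuous, and constant on } B(0,R)^c,
\end{equation}
and $\omega(r):=\sup\{|u_0(x)-u_0(y)|:|x-y|\le r\}$. Weak solutions are introduced in Definition \ref{def:weak}.

\begin{theorem}\label{thm:wp}
For every kernel $\mu$ and every seminorm $\sigma$, equations \eqref{eq:nl} and \eqref{eq:loc} have unique weak solutions $u^\mu$ and $u^\sigma$ with initial datum $u_0$. These agree with the viscosity solutions when $\mu$ satisfies the assumptions of \cite{CP} and, respectively, when $\sigma$ is a norm of class $C^2(\Rd\setminus\{0\})$.
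\end{theorem}

Consistency with the viscosity theory holds in fact for a much larger class of kernels, see Proposition \ref{prop:visc}. We can now state the main result.

\begin{theorem}\label{thm:main}
Let $\mu\neq0$ be a kernel, and set $u_\ep:=u^{\mu_\ep}$.
\begin{enumerate}
\item If $\int|z|\de\mu<+\infty$, then $u_\ep\to u^{\sigma_\mu}$ uniformly in $[0,+\infty)\times\Rd$ as $\ep\to0^+$.
\item Suppose that, for some $s\in(0,1]$ and $M\ge1$,
\begin{equation}\label{eq:tail}
\int|z|\,(1\wedge\eta|z|)\de\mu(z)\le M\eta^s\qquad\text{for all }\eta\in(0,1].
\end{equation}
Then there is $C=C(d,\mu,M,R)$ such that
\[
\sup_{[0,+\infty)\times\Rd}|u_\ep-u^{\sigma_\mu}|\le\omega\big(C\ep^{\frac s{4+3s}}\big)\qquad\text{for all }\ep\in(0,1].
\]
\item If $\int|z|\de\mu=+\infty$, then there are times $t_\ep\to0$ such that $u_\ep$ is constant on $[t_\ep,+\infty)\times\Rd$. In particular, no sequence $u_{\ep_n}$ with $\ep_n\to0$ converges locally uniformly in $[0,+\infty)\times\Rd$, unless $u_0$ is constant.
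\end{enumerate}
\end{theorem}

Thus the regularity and decay hypotheses of \cite{CP} can be replaced by one condition, which is also necessary. For the kernels of \cite{CP} and Lipschitz data the error is $O(\ep^{s/(4+3s)})$, and it is $O(\ep^{1/7})$ for any kernel with finite second moment. We are not aware of an earlier rate valid across singularities for this limit, even for radial kernels. We do not claim that the exponents are optimal.

The first two assertions follow from an estimate that involves no scaling structure. We put $\|f\|:=\max_{\Sd}|f|$ for a $1$-homogeneous function $f$, and
\[
\sigma_{\mu,r}(p):=\frac12\int_{|z|\le r}|z\cdot p|\de\mu(z),\qquad r\in(0,+\infty].
\]

\begin{theorem}\label{thm:est}
For all $R,T,M>0$ there is $C=C(d,R,T,M)$ with the following property. Let $\sigma$ be a seminorm with $\|\sigma\|\le M$, let $\mu$ be a kernel, and let $\delta>0$ and $r\in(0,+\infty]$ satisfy
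\begin{equation}\label{eq:close}
\int_{|z|\le r}|z|\Big(1\wedge\frac{|z|}{\delta^3}\Big)\de\mu\le\delta^4,\qquad
\mu(\{|z|>r\})\le\delta,\qquad
\|\sigma_{\mu,r}-\sigma\|\le\delta^6 .
\end{equation}
Then $|u^\mu-u^\sigma|\le\omega(C\delta)$ in $[0,T]\times\Rd$. Moreover, for any seminorm $\tilde\sigma$,
\begin{equation}\label{eq:holder}
|u^{\tilde\sigma}-u^\sigma|\le\omega\big(C\|\tilde\sigma-\sigma\|^{1/6}\big)\qquad\text{in }[0,T]\times\Rd .
\end{equation}
\end{theorem}

This also covers the logarithmic scaling of \cite{DFM} and the limit $s\to1$ of fractional flows, now with an arbitrary angular measure; see Example \ref{ex:frac}.

Our notion of solution is adapted from earlier work. The description of a flow by inequalities for the distance function goes back to Soner \cite{Son}. Its distributional form is due to Chambolle, Morini, and Ponsiglione \cite{CMP17}, and was carried over to fractional and Minkowski flows by Cagnetti, Morini, and Reggiani \cite{CMR}. The new ingredient is the way two flows $E(t)$ and $G(t)$ are compared. We replace $\frac14\dist(E,G)^2$ by its Laplace approximation
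\[
\Psi=-\ell^2\log\bigg[(\pi\ell^2)^{-d/2}\int_{\Rd}\exp\Big(-\frac{\dist(x,E)^2+\dist(x,G)^2}{2\ell^2}\Big)\de x\bigg].
\]
The time derivative of $\Psi$ is bounded below by an average of curvatures, which can be integrated by parts. The leading terms cancel, and the remainders are controlled by the semiconcavity of squared distances. Each jump $z$ is estimated separately, so that only moments of $\mu$ enter. No pointwise bound on any curvature is needed in the comparison.

\subsection*{Structure of the paper}
Section \ref{sec:K} compares our hypotheses with those of \cite{CP}. Sections \ref{sec:J} and \ref{sec:weak} introduce weak curvatures and weak solutions, and relate the latter to viscosity solutions. Section \ref{sec:static} contains the key estimates, which concern two fixed sets. In Section \ref{sec:apriori} we apply them to evolving sets and prove Theorem \ref{thm:wp}. Theorems \ref{thm:est} and \ref{thm:main} are proved in Section \ref{sec:conv}.

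\section{Assumptions on the kernel}\label{sec:K}
Our only standing assumptions on $\mu\ge0$ are evenness and \eqref{eq:levy}. In order to discuss viscosity solutions, we single out a class for which curvatures make sense pointwise. An even measurable function $K\ge0$ is called \emph{tame} if
\begin{equation}\label{eq:tame}
\sup_{e\in\Sd}\int_{\{|z\cdot e|\le\lambda|z|^2\}}K(z)\de z<+\infty\qquad\text{for all }\lambda>0 .
\end{equation}
Averaging over $e$ with $\lambda=1$ shows that $K\de z$ is then a kernel, which we identify with $K$. The integral in \eqref{eq:tame} is the curvature of a ball of radius $1/(2\lambda)$ at the point with normal $e$. Integrable kernels and the fractional kernels $|z|^{-d-s}$, $s\in(0,1)$, are tame.

\begin{remark}\label{rem:CP}
Let $K$ be as in \cite[Section 2]{CP}. Then $K$ is integrable outside every neighbourhood of $0$, and for each $\lambda$ its integral on
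\[
Q_\lambda(e):=\{z:2|z\cdot e|\le\lambda(|z|^2-|z\cdot e|^2)\}
\]
is bounded uniformly in $e$. The domain in \eqref{eq:tame} is contained in $Q_{3\lambda}(e)\cup\{|z|\ge1/(2\lambda)\}$, so $K$ is tame. Moreover, \eqref{eq:tail} holds with the exponent $s$ of \cite{CP}, because its left-hand side is at most
\[
\eta[K]+Cm\int_1^\infty(1\wedge\eta t)\,t^{-1-s}\de t .
\]
The Hessian of $\sigma_K$ at $e\in\Sd$ is the matrix $\int_{e^\perp}K(z)\,z\otimes z\de\mathcal H^{d-1}$, so that \eqref{eq:loc} is the limit equation of \cite{CP}.
\end{remark}

\begin{example}\label{ex:rough}
The following kernels satisfy \eqref{eq:tail} with $s=1$.
\begin{enumerate}
\item The function $K(z)=|z_d|^{-1/2}\chi_{B(0,1)}(z)$ is integrable. The rescaled curvature of the unit ball at $e_d$ equals $\ep^{-1}\int_{\{2|z_d|\le\ep|z|^2\}}K$, which diverges like $\ep^{-1/2}$.
\item For the nearest-neighbour interaction $\mu=\sum_{i=1}^d(\delta_{e_i}+\delta_{-e_i})$ one has $\sigma_\mu(p)=\sum_i|p_i|$. The limit is the crystalline flow whose Wulff shape is a cube.
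\end{enumerate}
\end{example}

\section{Preliminaries about weak curvatures}\label{sec:J}
From now on $C$ denotes a constant that depends only on $d$, unless otherwise stated. We write
\[
D_zf(x):=f(x+z)-f(x),\qquad R_zf:=D_zf-z\cdot\nabla f .
\]
We denote by $\Sgn$ the subdifferential of the absolute value, so that $\Sgn(0)=[-1,1]$, and by $\sgn$ its selection with $\sgn0=0$. For a Lipschitz function $a$ and $\phi\in W^{1,1}(\Rd)$ we define
\begin{align*}
J_z(a;\phi)&:=\int_{\Rd}\max\{\xi\,D_z\phi(x):\xi\in\Sgn(D_za(x))\}\de x,\\
J_\mu(a;\phi)&:=\frac12\int J_z(a;\phi)\de\mu(z),\\
J_\sigma(a;\phi)&:=\int_{\Rd}\max\{\xi\cdot\nabla\phi(x):\xi\in\partial\sigma(\nabla a(x))\}\de x .
\end{align*}
The last two are the one-sided derivatives at $a$, in the direction $\phi$, of the nonlocal and local total variations. Formally, $-J_\mu(a;\phi)=\int\phi(x)H_\mu(\{a\le a(x)\},x)\de x$, and similarly for $J_\sigma$. All three functionals are positively homogeneous in $\phi$, and
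\begin{equation}\label{eq:Jz}
|J_z(a;\phi)-J_z(a;\psi)|\le\min\big\{2\|\phi-\psi\|_{L^1},\,|z|\,\|\nabla(\phi-\psi)\|_{L^1}\big\}.
\end{equation}
The letter $J$ will stand for either $J_\mu$ or $J_\sigma$, with $[J]:=[\mu]$ or $[J]:=\|\sigma\|$ accordingly. In both cases
\begin{equation}\label{eq:Jlip}
|J(a;\phi)-J(a;\psi)|\le[J]\,\|\phi-\psi\|_{W^{1,1}} .
\end{equation}

\begin{lemma}\label{lem:usc}
Let $a_n$ be $1$-Lipschitz functions converging pointwise to $a$, and let $\phi_n\to\phi$ in $W^{1,1}(\Rd)$.
\begin{enumerate}
\item If $z_n\to z$, then $\limsup J_{z_n}(a_n;\phi_n)\le J_z(a;\phi)$. Also, $\limsup J_\mu(a_n;\phi_n)\le J_\mu(a;\phi)$.
\item If $\sigma_n\to\sigma$ and $\nabla a_n\to\nabla a$ a.e., then $\limsup J_{\sigma_n}(a_n;\phi_n)\le J_\sigma(a;\phi)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Up to errors that vanish in the limit, we may replace $D_{z_n}\phi_n$ by $D_z\phi$ and $\nabla\phi_n$ by $\nabla\phi$. Limit points of elements of $\Sgn(D_{z_n}a_n(x))$ lie in $\Sgn(D_za(x))$, and the analogous fact holds for $\partial\sigma_n(\nabla a_n(x))$. We conclude by Fatou's lemma, using \eqref{eq:Jz} for the integration in $z$.
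\end{proof}

We also recall some standard facts on the distance $a$ from a nonempty closed set $E$. If $\alpha:=a^2/2$, then $\alpha-|x|^2/2$ is concave, being an infimum of affine functions. For a.e.\ $x$ we have $\nabla\alpha(x)=a(x)\nabla a(x)=x-y$, where $y$ is the point of $E$ closest to $x$. Hence
\begin{equation}\label{eq:semi}
|\nabla\alpha|=a,\qquad R_z\alpha\le\tfrac12|z|^2\qquad\text{a.e., for all }z .
\end{equation}
By concavity, if distance functions $a_n$ converge pointwise to $a$, then $\nabla\alpha_n\to\nabla\alpha$ a.e.

\section{Weak and viscosity level-set flows}\label{sec:weak}
Along a smooth flow, the time derivative of the distance $a$ from the evolving set is bounded below by the curvature of the sublevel sets of $a$. The next definition is this inequality, multiplied by $a$.

\begin{definition}\label{def:weak}
Let $J=J_\mu$ (resp.\ $J=J_\sigma$). A continuous function $u\colon[0,+\infty)\times\Rd\to\R$ is a \emph{weak solution} to \eqref{eq:nl} (resp.\ \eqref{eq:loc}) if the following hold.
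\begin{enumerate}
\item For some $R$, $u$ is constant on $[0,+\infty)\times B(0,R)^c$. Moreover, $\min u(t,\cdot)$ is nondecreasing and $\max u(t,\cdot)$ is nonincreasing in $t$.
\item Let $c\in\R$, and let either $E(t)=\{u(t,\cdot)\le c\}$ or $E(t)=\{u(t,\cdot)\ge c\}$. Set $T_E:=\sup\{t:E(t)\ne\emptyset\}$, with $\sup\emptyset=0$, and $a(t,x):=\dist(x,E(t))$. Then
\begin{equation}\label{eq:weak}
\iint\frac{a^2}2\,\partial_t\phi\de x\de t\le\int J\big(a(t);a(t)\phi(t)\big)\de t
\end{equation}
for all nonnegative $\phi\in C_c^\infty((0,T_E)\times\Rd)$.
\end{enumerate}
\end{definition}

By (i), $E(t)$ meets $\overline{B(0,R)}$ for all $t<T_E$, whence $a(t,x)\le|x|+R$.

For a tame kernel $K$ we use the notion of viscosity solution adopted in \cite{CP}. A bounded continuous function $u$ is a \emph{supersolution} if, whenever $\psi$ is of class $C^2$ and $u-\psi$ has a minimum at $(t,x)$ with $t>0$,
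\[
\partial_t\psi(t,x)+|\nabla\psi(t,x)|\,H_K(\{\psi(t,\cdot)>\psi(t,x)\},x)\ge0 .
\]
The second term is omitted if $\nabla\psi(t,x)=0$. We call $u$ a \emph{viscosity solution} if $u$ and $-u$ are supersolutions. For a norm $\sigma\in C^2(\Rd\setminus\{0\})$, viscosity solutions to \eqref{eq:loc} are those of \cite{CGG}. We shall use the following known results.

\begin{theorem}\label{thm:known}
\leavevmode
\begin{enumerate}
\item \emph{(\cite{CMP15,CGG}; see also \cite[Section 4]{CP}.)} Let $K\in C_c^\infty(\Rd\setminus\{0\})$ be even and nonnegative, and let $\sigma\in C^2(\Rd\setminus\{0\})$ be a norm. For Lipschitz data satisfying \eqref{eq:datum}, equations \eqref{eq:nl} and \eqref{eq:loc} have bounded continuous viscosity solutions, and the comparison principle holds.
\item \emph{(\cite[Lemma 2.6 with its proof, and Section 2.3]{CMNP2}.)} If $\sigma$ is as above, $u$ is a viscosity solution to \eqref{eq:loc}, and $a$ is as in Definition \ref{def:weak}, then $\partial_ta\ge\dive(\nabla\sigma(\nabla a))$ in the sense of distributions in $\{0<t<T_E,\ a>0\}$.
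\end{enumerate}
\end{theorem}

Balls have nonnegative curvature. Therefore, comparison with stationary, radially monotone functions shows that the solutions in (i) are constant on $[0,+\infty)\times B(0,R)^c$, with the same $R$ as in \eqref{eq:datum}.

\begin{proposition}\label{prop:visc}
Let $u$ be a viscosity solution either to \eqref{eq:nl} with a tame kernel $K$, or to \eqref{eq:loc} with a norm $\sigma\in C^2(\Rd\setminus\{0\})$. If $u$ is constant on $[0,+\infty)\times B(0,R)^c$ for some $R$, then it is a weak solution.
\end{proposition}
\begin{proof}
The monotonicity of the extrema follows by using test functions that depend on time only. As for \eqref{eq:weak}, it is enough to consider $E(t)=\{u(t,\cdot)\le0\}$. Let $\Omega:=\{0<t<T_E,\ u>0\}$.

\smallskip
\noindent\textbf{Step 1: for all nonnegative $\phi\in C_c^\infty(\Omega)$,}
\begin{equation}\label{eq:inner}
\iint a\,\partial_t\phi\de x\de t\le\int J(a(t);\phi(t))\de t .
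\end{equation}
In the local case this follows from Theorem \ref{thm:known}(ii). In the nonlocal case we use an inf-convolution, as in the proof of that result. The function $\theta_\eta(v):=\eta(v+e^{v/\eta})$ is an increasing diffeomorphism of $\R$. For $(t,x)\in\R\times\Rd$ we set
\[
a_\eta(t,x):=\min_{s\ge0,\ y\in\Rd}\Big\{|x-y|+\frac{|t-s|^2}\eta+\theta_\eta(u(s,y))\Big\}.
\]
This function is bounded below and $1$-Lipschitz in $x$, and $a_\eta\le a+\eta$ for $0<t<T_E$. If $\eta_n\to0$ and $(t_n,x_n)\to(t,x)\in(0,T_E)\times\Rd$, the corresponding minimizers are bounded and accumulate only on $\{t\}\times E(t)$. This has two consequences. First, $a_\eta\to a$ pointwise in $(0,T_E)\times\Rd$. Second, given an open set $U\Subset\Omega$ that contains the support of $\phi$, there is $\lambda>0$ such that, for small $\eta$, all minimizers for points of $U$ satisfy $s>0$ and $|x-y|\ge1/(2\lambda)$. In particular, $a_\eta$ is locally semiconcave in $U$.

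By Alexandrov's theorem, $a_\eta$ has a second-order expansion at a.e.\ $(t,x)\in U$. Fix such a point and a minimizer $(s,y)$. Then $e:=\nabla a_\eta(t,x)=(x-y)/|x-y|$, and
\begin{equation}\label{eq:upper}
D_za_\eta(t,x)\le e\cdot z+\lambda|z|^2\qquad\text{for all }z\in\Rd .
\end{equation}
Let $\psi_0$ be the tangent affine function of $a_\eta$ at $(t,x)$, minus $N$ times the squared distance from $(t,x)$. For large $N\ge\lambda$ we have $\psi_0<a_\eta$ at all other points. By adding to $\psi_0$ smooth functions supported away from $(t,x)$, we find smooth $\psi_k$ such that $\psi_0\le\psi_k\le a_\eta$ and $\psi_k\to a_\eta$ pointwise. The function
\[
(s',y')\mapsto\theta_\eta^{-1}\Big(\psi_k(t+s'-s,\,x+y'-y)-|x-y|-\frac{|t-s|^2}\eta\Big)
\]
touches $u$ from below at $(s,y)$. Let $\sg:=1$ on $(0,+\infty)$ and $\sg:=-1$ on $(-\infty,0]$. As $K$ is even and $|e|=1$, the supersolution property reads
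\[
\partial_ta_\eta(t,x)\ge\int\big[\sg(D_z\psi_k(t,x))-\sg(e\cdot z)\big]K(z)\de z .
\]
The integrand vanishes outside $\{|e\cdot z|\le N|z|^2\}$. Since $\psi_k\le a_\eta$, we also have $\sg(D_z\psi_k)\to\sg(D_za_\eta)$ for each $z$. By \eqref{eq:tame} and dominated convergence,
\[
\partial_ta_\eta\ge\lim_{r\to0^+}h_r\quad\text{a.e.\ in }U,\qquad\text{where }h_r:=\int_{|z|>r}\sg(D_za_\eta)K(z)\de z .
\]
By \eqref{eq:upper} and \eqref{eq:tame}, the functions $h_r$ are bounded above in $U$ uniformly in $r$. Fatou's lemma gives
\[
-\iint a_\eta\,\partial_t\phi\ge\limsup_{r\to0^+}\iint\phi\,h_r .
\]
Since $|\nabla a_\eta|=1$ a.e.\ in $U$, for a.e.\ $t$ every level set of $a_\eta(t,\cdot)$ meets $\{\phi(t,\cdot)>0\}$ in a null set. We may thus replace $\sg$ by the odd function $\sgn$ in the last integral. The change of variables $(x,z)\mapsto(x+z,-z)$ then yields
\[
\int\phi\,h_r\de x=-\frac12\int_{|z|>r}\int\sgn(D_za_\eta)D_z\phi\de x\,K\de z\ge-\frac12\int_{|z|>r}J_z(a_\eta;\phi)K\de z .
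\]
Hence $a_\eta$ satisfies \eqref{eq:inner}, and so does $a$, by Lemma \ref{lem:usc} and Fatou's lemma.

\smallskip
\noindent\textbf{Step 2: for each $\delta>0$ there is $\tau_\delta>0$ such that $a(t,x)\ge\delta$ implies $u(\cdot,x)>0$ on $[t,t+\tau_\delta]$.}
Let $V>0$ bound the curvatures of all balls of radius at least $\delta/8$, and put $\tau_\delta:=\delta/(8V)$. Choose a smooth nonincreasing function $g$ that equals $\min_{\overline{B(x,\delta/2)}}u(t,\cdot)>0$ on $[0,\delta/4]$ and $\inf u-1$ on $[\delta/2,+\infty)$. Then $(t',y)\mapsto g(|y-x|+V(t'-t))$ is a smooth classical subsolution for $t'\in[t,t+\tau_\delta]$. It lies below $u$ at time $t$, hence on the whole interval, and the claim follows.

\smallskip
\noindent\textbf{Step 3: conclusion.}
Let $\phi$ be as in \eqref{eq:weak}, and put $f(r):=\frac12((r-\delta)^+)^2$ and $\psi_t:=f'(a(t))\phi(t)$. By Step 2, for small $\tau$ the compact set $[t,t+\tau]\times\operatorname{supp}\psi_t$ lies in $\Omega$. By \eqref{eq:Jlip}, inequality \eqref{eq:inner} extends to Lipschitz test functions. Together with the convexity of $f$, it gives for a.e.\ $t$
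\begin{align*}
\int\big[f(a(t+\tau))-f(a(t))\big]\phi(t)\de x&\ge\int\big[a(t+\tau)-a(t)\big]\psi_t\de x\\
&\ge-\int_t^{t+\tau}J(a(s);\psi_t)\de s .
\end{align*}
We divide by $\tau$, integrate in $t$, and let $\tau\to0$. By \eqref{eq:Jlip} and the continuity of translations in $L^1(\R;W^{1,1}(\Rd))$, we get $\iint f(a)\partial_t\phi\le\int J(a(t);\psi_t)\de t$. Letting $\delta\to0$ proves \eqref{eq:weak}.
\end{proof}

\section{Convergence of the curvatures in Gaussian mean}\label{sec:static}
In this section we fix $\ell>0$ and two nonempty closed sets $E,G\subset\Rd$, at least one of which is bounded. Let $a$ and $b$ be the distances from $E$ and $G$, and set
\begin{gather*}
L:=\dist(E,G),\qquad\alpha:=\frac{a^2}2,\qquad\beta:=\frac{b^2}2,\qquad S:=\alpha+\beta,\qquad\rho:=\sqrt S,\\
P:=\nabla\alpha,\qquad Q:=\nabla\beta,\qquad W:=P+Q=\nabla S .
\end{gather*}
We further introduce
\begin{gather*}
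\gamma:=\frac{e^{-S/\ell^2}}{\int e^{-S/\ell^2}\de x},\qquad\av f:=\int f\gamma\de x,\qquad\Lambda:=\av S^{1/2},\\
\Psi:=-\ell^2\log\Big[(\pi\ell^2)^{-d/2}\int e^{-S/\ell^2}\de x\Big].
\end{gather*}
The density $\gamma$ has Gaussian decay, which justifies all the integrations by parts below, and $\nabla\gamma=-\ell^{-2}\gamma W$. Since $|P|=a$, $|Q|=b$, and $\rho$ lies between $a$ and $b$, we have
\begin{equation}\label{eq:elem}
L\le a+b\le2\rho,\qquad|a-\rho|\le|a-b|\le|W|,\qquad|\nabla\rho|\le1 .
\end{equation}

\begin{lemma}\label{lem:laplace}
There is $C_0=C_0(d)\ge2$ with the following property. If both sets meet $\overline{B(0,R)}$, one of them is contained in it, and $\ell\le R$, then
\[
\frac{L^2}4-C_0\ell^2\log\frac{2R}\ell\le\Psi\le\frac{L^2}4,\qquad\Lambda^2\le\Psi+C_0\ell^2\log\frac{2R}\ell .
\]
\end{lemma}
\begin{proof}
If $x_0$ is the midpoint of a shortest segment from $E$ to $G$, then $S\le L^2/4+|x-x_0|^2$. This gives $\Psi\le L^2/4$. On the other hand, $S\ge L^2/4$ everywhere. Since $L\le2R$, we also have $S\ge\frac12(|x|-R)^2\ge L^2/4+|x|^2/8$ for $|x|\ge4R$. Thus
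\[
\int e^{-S/(k\ell^2)}\de x\le CR^de^{-L^2/(4k\ell^2)},\qquad k=1,2 .
\]
The case $k=1$ gives the lower bound on $\Psi$. The case $k=2$ and Jensen's inequality give
\[
e^{\Lambda^2/(2\ell^2)}\le\big\langle e^{S/(2\ell^2)}\big\rangle\le C(R/\ell)^de^{L^2/(8\ell^2)},
\]
from which the last assertion follows.
\end{proof}

In the rest of the section we assume that
\begin{equation}\label{eq:sep}
L\ge2\ell,\qquad\text{so that}\quad\rho\ge\ell\quad\text{and}\quad\Lambda\ge\av\rho\ge\ell .
\end{equation}
The next lemma turns the one-sided bound \eqref{eq:semi} into two-sided bounds in the mean.

\begin{lemma}\label{lem:moments}
For all $z\in\Rd$,
\[
\av{|W|^2}\le2d\ell^2,\qquad\av{\rho\,|R_z\alpha|}\le\frac32\Lambda|z|^2,\qquad\int\rho\,|R_z\gamma|\de x\le\frac{3\Lambda|z|^2}{\ell^2}.
\]
\end{lemma}
\begin{proof}
The first estimate is the distributional inequality $\dive W\le2d$ tested with $\gamma$.

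The function $h(s):=\sqrt s\,e^{-s/\ell^2}$ is decreasing on $[\ell^2,+\infty)$, so $\Phi(s):=\int_s^\infty h$ is convex there. Hence $R_z(\Phi(S))\ge-h(S)R_zS$. The left-hand side has zero integral, so $\av{\rho R_zS}\ge0$. By \eqref{eq:semi} for $\beta$, we infer that $\av{\rho R_z\alpha}\ge-\Lambda|z|^2/2$. As $|R_z\alpha|\le|z|^2-R_z\alpha$, the second estimate follows.

By the convexity of the exponential, $R_z\gamma\ge-\ell^{-2}\gamma R_zS\ge-\ell^{-2}|z|^2\gamma$. Therefore $|R_z\gamma|\le R_z\gamma+2\ell^{-2}|z|^2\gamma$. By the concavity of the square root,
\[
\int\rho\,R_z\gamma\de x=\av{R_{-z}\rho}\le\av{\frac{R_{-z}S}{2\rho}}\le\frac{|z|^2}{2\ell}\le\frac{\Lambda|z|^2}{2\ell^2},
\]
and the third estimate is proved.
\end{proof}

We shall bound the local and the nonlocal curvatures by a common quantity, which is linear in the surface tension. For a seminorm $\sigma$, let
\begin{align*}
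I_\sigma&:=\av{\sigma(\nabla a)+\ell^{-2}a\,(\sigma(Q)-\sigma(P))},\\
I^*_\sigma&:=\av{\sigma(\nabla b)+\ell^{-2}b\,(\sigma(P)-\sigma(Q))}.
\end{align*}
Since $\sigma$ is even, $|\sigma(P)-\sigma(Q)|\le\|\sigma\||W|$. Moreover, $\av{a|W|}\le C\Lambda\ell$ by the Cauchy--Schwarz inequality. Therefore
\begin{equation}\label{eq:crude}
\|\nabla(a\gamma)\|_{L^1}\le C\frac\Lambda\ell,\qquad|I_\sigma|\le C\|\sigma\|\frac\Lambda\ell,\qquad|I_{\tilde\sigma}-I_\sigma|\le C\|\tilde\sigma-\sigma\|\frac{\Lambda^2}{\ell^2},
\end{equation}
where the last bound uses only that $a(a+b)\le4S$.

\begin{lemma}\label{lem:jump}
For every seminorm $\sigma$ we have $J_\sigma(a;a\gamma)\le I_\sigma$. For every $z\in\Rd$, setting $\sigma_z(p):=|z\cdot p|$, we have
\[
J_z(a;a\gamma)\le I_{\sigma_z}+C|z|\Big[\frac\ell L+\frac\Lambda\ell\Big(1\wedge\frac{|z|}\ell\Big)\Big].
\]
\end{lemma}
\begin{proof}
If $\xi\in\partial\sigma(\nabla a)$, then $\xi\cdot\nabla a=\sigma(\nabla a)$, $\xi\cdot P=\sigma(P)$, and $\xi\cdot Q\ge-\sigma(Q)$. Since $\nabla(a\gamma)=\gamma[\nabla a-\ell^{-2}a(P+Q)]$, the first assertion follows.

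If $|z|\ge\ell$, the second assertion follows from \eqref{eq:Jz} and \eqref{eq:crude}. Otherwise we write
\[
D_z(a\gamma)=\gamma D_za-\ell^{-2}a\gamma\,z\cdot(P+Q)+aR_z\gamma+D_za\,D_z\gamma .
\]
Any $\xi\in\Sgn(D_za)=\Sgn(D_z\alpha)$ satisfies
\[
\xi D_za\le|z\cdot\nabla a|+|R_za|,\qquad\xi\,z\cdot P\ge|z\cdot P|-2|R_z\alpha|,\qquad\xi\,z\cdot Q\ge-|z\cdot Q| .
\]
Consequently,
\[
J_z(a;a\gamma)-I_{\sigma_z}\le\av{|R_za|}+\frac2{\ell^2}\av{a|R_z\alpha|}+\int a|R_z\gamma|\de x+|z|^2\|\nabla\gamma\|_{L^1}.
\]
By Lemma \ref{lem:moments}, the last three terms are at most $C\Lambda|z|^2/\ell^2$. To handle the first, note that $R_z\alpha=aR_za+\frac12(D_za)^2$, that $|R_za|\le2|z|$, and that $L\le2a+|W|$. Hence
\[
L|R_za|\le2|R_z\alpha|+|z|^2+2|z||W| .
\]
Lemma \ref{lem:moments} and \eqref{eq:sep} now give $\av{|R_za|}\le C(\Lambda|z|^2/\ell^2+|z|\ell/L)$.
\end{proof}

A direct estimate shows only that $I_\sigma+I_\sigma^*$ is bounded. The following cancellation is the central point of the paper.

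\begin{lemma}\label{lem:cancel}
For every seminorm $\sigma$ we have $|I_\sigma+I^*_\sigma|\le C\|\sigma\|\,\ell/L$.
\end{lemma}
\begin{proof}
We may assume that $\|\sigma\|=1$. Consider the vector field
\[
Z:=\big(\sigma(P)-\sigma(Q)\big)\frac{P-Q}{a+b},\qquad\text{for which}\quad Z\cdot W=(a-b)\big(\sigma(P)-\sigma(Q)\big).
\]
We have
\[
\Big|\sigma(\nabla a)-\frac{2\sigma(P)}{a+b}\Big|=\sigma(\nabla a)\frac{|a-b|}{a+b}\le\frac{|W|}L,
\]
and likewise for $b$. Since $\av{|W|}\le C\ell$, it suffices to prove that
\begin{equation}\label{eq:goal}
\bigg|\av{2\,\frac{\sigma(P)+\sigma(Q)}{a+b}-\frac{Z\cdot W}{\ell^2}}\bigg|\le\frac CL\av{|W|}.
\end{equation}

We may suppose that $E$ and $G$ are finite. Indeed, take increasing sequences of finite subsets with dense unions in $E$ and $G$. Their mutual distance is at least $L$, the corresponding functions $S_n$ decrease to $S$, and $P_n\to P$, $Q_n\to Q$ a.e. So \eqref{eq:goal} passes to the limit by dominated convergence.

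For finite sets, $\Rd$ splits into finitely many convex polyhedra, on each of which $P=x-y$ and $Q=x-y'$ for fixed $y\in E$ and $y'\in G$. Let $\Gamma$ be the union of the $(d-1)$-dimensional interfaces, and let $\nu$ be a unit normal to $\Gamma$. We mark traces with $\pm$, so that $\nu$ points to the $+$ side. If a field $Y$ is locally Lipschitz on each closed polyhedron, and $Y$ and $\nabla Y$ grow polynomially, the divergence theorem gives
\begin{equation}\label{eq:div}
\av{\dive Y-\ell^{-2}\,Y\cdot W}=\int_\Gamma(Y^--Y^+)\cdot\nu\,\gamma\de\mathcal H^{d-1}.
\end{equation}
Here $\dive Y$ is computed inside the polyhedra. For $Y=Z$ we find
\[
\dive Z=\frac{(\nabla\sigma(P)-\nabla\sigma(Q))\cdot(P-Q)}{a+b}-\big(\sigma(P)-\sigma(Q)\big)\frac{(P-Q)\cdot\nabla(a+b)}{(a+b)^2}
\]
a.e. Using Euler's identity and $P-Q=2P-W=W-2Q$, we obtain
\begin{equation}\label{eq:divZ}
\Big|\dive Z-2\,\frac{\sigma(P)+\sigma(Q)}{a+b}\Big|\le\frac{4|W|}L .
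\end{equation}

We turn to the interfaces. If the closest point of $E$ changes across one of them, then the interface lies in the bisector of the two closest points. The same is true for $G$. Thus
\[
P^--P^+=k\nu,\qquad Q^--Q^+=k'\nu,\qquad k,k'\ge0,\quad k+k'>0 .
\]
Moreover, $|P^\pm\cdot\nu|=k/2$ if $k>0$, and $|Q^\pm\cdot\nu|=k'/2$ if $k'>0$. Put $w:=|W^+|+|W^-|$, and observe that $w\ge k+k'$. Whichever of $k,k'$ is positive, the identity $P-Q=2P-W=W-2Q$ shows that $|(P-Q)^\pm\cdot\nu|\le2w$. We also have $|\sigma(P^\pm)-\sigma(Q^\pm)|\le w$. Each of these two factors jumps by at most $k+k'$, while $a+b$ is continuous. Hence
\begin{equation}\label{eq:jumpZ}
|(Z^--Z^+)\cdot\nu|\le\frac3L\,w\,(k+k').
\end{equation}

To integrate this bound, we use \eqref{eq:div} with $Y=|W|W$. Inside the polyhedra $\nabla W$ is twice the identity, so $\dive Y=2(d+1)|W|$. On $\Gamma$ we have $\nu=(W^--W^+)/(k+k')$, and the elementary inequality
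\[
(|p|p-|q|q)\cdot(p-q)\ge\tfrac12(|p|+|q|)|p-q|^2
\]
gives $(Y^--Y^+)\cdot\nu\ge w(k+k')/2$. Since $Y\cdot W\ge0$, we conclude that
\[
\int_\Gamma w\,(k+k')\,\gamma\de\mathcal H^{d-1}\le4(d+1)\av{|W|}.
\]
Combined with \eqref{eq:divZ}, \eqref{eq:jumpZ}, and \eqref{eq:div} for $Y=Z$, this proves \eqref{eq:goal}.
\end{proof}

\begin{proposition}\label{prop:static}
Assume \eqref{eq:sep}. Let $\sigma,\tilde\sigma$ be seminorms, let $\mu$ be a kernel, and let $r\in(0,+\infty]$ be such that $\sigma_{\mu,r}$ is finite. Then
\begin{align}
J_{\tilde\sigma}(a;a\gamma)+J_\sigma(b;b\gamma)&\le C\Big[\|\sigma\|\frac\ell L+\|\tilde\sigma-\sigma\|\frac{\Lambda^2}{\ell^2}\Big],\label{eq:ll}\\
J_\mu(a;a\gamma)+J_\sigma(b;b\gamma)&\le C\Big[(\|\sigma\|+\|\sigma_{\mu,r}\|)\frac\ell L+\|\sigma_{\mu,r}-\sigma\|\frac{\Lambda^2}{\ell^2}\notag\\
&\qquad+\frac\Lambda\ell\int_{|z|\le r}|z|\Big(1\wedge\frac{|z|}\ell\Big)\de\mu+\Lambda\,\mu(\{|z|>r\})\Big],\label{eq:nll}\\
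J_\mu(a;a\gamma)+J_\mu(b;b\gamma)&\le C\int\ell\wedge|z|\de\mu .\label{eq:nn}
\end{align}
\end{proposition}
\begin{proof}
By Lemma \ref{lem:jump} with the sets exchanged, $J_\sigma(b;b\gamma)\le I_\sigma^*$. So \eqref{eq:ll} follows from Lemmas \ref{lem:jump} and \ref{lem:cancel} and from \eqref{eq:crude}.

To get \eqref{eq:nll}, we integrate the second estimate of Lemma \ref{lem:jump} over $\{|z|\le r\}$, noting that
\[
\frac12\int_{|z|\le r}I_{\sigma_z}\de\mu=I_{\sigma_{\mu,r}},\qquad\int_{|z|\le r}|z|\de\mu\le2d\,\|\sigma_{\mu,r}\| .
\]
For $|z|>r$ we use $J_z(a;a\gamma)\le2\av a\le C\Lambda$. We then conclude as before.

Finally, let $\xi\in\Sgn(D_za)$ and $\xi'\in\Sgn(D_zb)$. If $\xi+\xi'>0$, then $\xi,\xi'>-1$, so $D_za\ge0$ and $D_zb\ge0$. Since $\rho\gamma$ is a decreasing function of $S\ge\ell^2$, this implies $D_z(\rho\gamma)\le0$. The case $\xi+\xi'<0$ is symmetric. Hence $J_z(a;\rho\gamma)+J_z(b;\rho\gamma)\le0$. By \eqref{eq:elem} and Lemma \ref{lem:moments},
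\[
\|(a-\rho)\gamma\|_{L^1}\le C\ell,\qquad\|\nabla((a-\rho)\gamma)\|_{L^1}\le2+\ell^{-2}\av{|W|^2}\le C,
\]
and the same holds for $b$. Thus \eqref{eq:nn} follows from \eqref{eq:Jz}.
\end{proof}

\section{A priori estimates and well-posedness}\label{sec:apriori}
We now transfer the previous estimates to solutions of two possibly different equations.

\begin{proposition}\label{prop:dyn}
Let $u$ and $v$ be weak solutions associated with $J$ and $J'$, both constant on $[0,+\infty)\times B(0,R)^c$. Let $\Delta,T>0$ and $\ell\in(0,R]$ satisfy
\begin{equation}\label{eq:small}
C_0\ell^2\log\frac{2R}\ell\le\frac{\Delta^2}{16}.
\end{equation}
Suppose that, in the notation of Section \ref{sec:static},
\begin{equation}\label{eq:hyp}
J(a;a\gamma)+J'(b;b\gamma)\le\frac{\Delta^2}{8T}\quad\text{for all pairs of sets with }L\ge\frac\Delta2,\ \Lambda\le\Delta .
\end{equation}
Then
\[
v-u\le m:=\sup_{|x-y|\le\Delta}\big(v(0,y)-u(0,x)\big)\qquad\text{in }[0,T]\times\Rd .
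\]
\end{proposition}

Note that \eqref{eq:small} implies $\ell\le\Delta/4$, so the pairs in \eqref{eq:hyp} satisfy \eqref{eq:sep}.

\begin{proof}
Suppose that the conclusion fails. Then there are levels $c,c'$ with $c'-c>m$ such that the sets
\[
E(t):=\{u(t,\cdot)\le c\},\qquad G(t):=\{v(t,\cdot)\ge c'\}
\]
intersect for all $t$ in a nonempty open subinterval of $(0,T_0)$, where $T_0:=\min\{T,T_E,T_G\}$. Since $v-u\le m$ outside $B(0,R)$, one of the two families is contained in $B(0,R)$. We regard the quantities of Section \ref{sec:static} as functions of $t\in[0,T_0)$. By the definition of $m$ and by compactness, $L(t)>\Delta$ for small $t$.

\smallskip
\noindent\textbf{Step 1: in the sense of distributions on $(0,T_0)$,}
\begin{equation}\label{eq:lyap}
\Psi'\ge-g,\qquad g:=J(a;a\gamma)+J'(b;b\gamma).
\end{equation}
We have $a,b\le|x|+R$ and $S\ge\frac12((|x|-R)^+)^2$. So $\gamma$ and $|\nabla\gamma|$ are bounded by a Gaussian independent of $t$, and $g$ is bounded.

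Let $\vartheta_\tau$ be a standard mollifier on $\R$, and let $S^\tau:=\vartheta_\tau*S$ be the mollification in time. Define $\gamma^\tau$ and $\Psi^\tau$ as $\gamma$ and $\Psi$, with $S^\tau$ in place of $S$. By \eqref{eq:Jlip} and approximation, for fixed $t$ we may test the inequalities \eqref{eq:weak} for $a$ and $b$ with $(s,x)\mapsto\vartheta_\tau(t-s)\gamma^\tau(t,x)$. We get
\begin{align*}
(\Psi^\tau)'(t)&=\int\partial_tS^\tau(t)\,\gamma^\tau(t)\de x\\
&\ge-\int\vartheta_\tau(t-s)\Big[J\big(a(s);a(s)\gamma^\tau(t)\big)+J'\big(b(s);b(s)\gamma^\tau(t)\big)\Big]\de s .
\end{align*}
Let $X$ be the space $W^{1,1}(\Rd)$ with the weight $1+|x|$. By dominated convergence, $\gamma^\tau\to\gamma$ in $L^1_{\rm loc}((0,T_0);X)$. Replacing $\gamma^\tau(t)$ by $\gamma(s)$ changes the last line by at most a constant times $\int\vartheta_\tau(t-s)\|\gamma^\tau(t)-\gamma(s)\|_X\de s$. This tends to $0$ in $L^1_{\rm loc}(0,T_0)$ by the continuity of translations, and \eqref{eq:lyap} follows.

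\smallskip
\noindent\textbf{Step 2: the sets stay apart.}
By \eqref{eq:lyap}, $\Psi$ agrees a.e.\ with a function $\bar\Psi$ that is the sum of a Lipschitz function and a right-continuous nondecreasing one. In particular, $\bar\Psi$ is upper semicontinuous. Lemma \ref{lem:laplace} and \eqref{eq:small} give $\bar\Psi\ge3\Delta^2/16$ for small times.

Assume that $\bar\Psi<\Delta^2/16$ somewhere in $(0,T_0)$, and let
\[
t_1:=\inf\{t:\bar\Psi(t)<\Delta^2/16\},\qquad t_0:=\sup\{t\le t_1:\bar\Psi(t)\ge3\Delta^2/16\}.
\]
Then $\bar\Psi(t_0)-\bar\Psi(t_1)\ge\Delta^2/8$, and $\Delta^2/16\le\bar\Psi\le3\Delta^2/16$ on $(t_0,t_1)$. By Lemma \ref{lem:laplace}, $L\ge\Delta/2$ and $\Lambda\le\Delta$ a.e.\ on this interval. Hence \eqref{eq:lyap} and \eqref{eq:hyp} yield
\[
\frac{\Delta^2}8\le\int_{t_0}^{t_1}g\de t\le\frac{\Delta^2}{8T}(t_1-t_0)<\frac{\Delta^2}8,
\]
which is absurd. So $L^2/4\ge\Psi\ge\Delta^2/16$ a.e.\ in $(0,T_0)$. This contradicts the choice of $c$ and $c'$.
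\end{proof}

\begin{proposition}\label{prop:comp}
Two weak solutions $u,v$ of the same equation satisfy
\[
\sup(v-u)\le\sup\big(v(0,\cdot)-u(0,\cdot)\big).
\]
If $u(0,\cdot)=u_0$, then $|u(t,x)-u(t,y)|\le\omega(|x-y|)$. If moreover $[J]\le M$ and $R$ is as in Definition \ref{def:weak}, there is $\kappa=\kappa(d,M,R)>0$ such that, for all $\eta\in(0,1]$,
\[
|u(t_2,x)-u(t_1,x)|\le\omega(4\eta)\qquad\text{whenever }0\le t_2-t_1<\kappa\eta^3 .
\]
\end{proposition}
\begin{proof}
Fix $\Delta,T>0$. By \eqref{eq:nn}, or by \eqref{eq:ll} with $\tilde\sigma=\sigma$, the hypotheses of Proposition \ref{prop:dyn} hold for small $\ell$. Letting $\Delta\to0$ and $T\to+\infty$ gives the first assertion. The second follows by comparing $u$ with its translates.

For the third, suppose that $u(t_2,x_0)<c<u(t_1,x_0)-\omega(4\eta)$ for some $c$; the opposite case is symmetric. Then $|x_0|\le R$. Let $E(t):=\{u(t,\cdot)\le c\}$, so that $T_E>t_2$. On $B(x_0,\eta)$ we have $a\ge3\eta$ at times close to $t_1$, and $a\le\eta$ at times close to $t_2$. If $\phi$ is a standard mollifier supported in this ball, \eqref{eq:weak} and \eqref{eq:Jlip} give
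\[
\frac{\mathrm d}{\mathrm dt}\int\frac{a^2}2\,\phi\de x\ge-\frac{CM(1+R)}\eta
\]
in the sense of distributions. Therefore $4\eta^2\le CM(1+R)(t_2-t_1)/\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wp}]
Uniqueness follows from Proposition \ref{prop:comp}. Consistency then follows from Proposition \ref{prop:visc} and Remark \ref{rem:CP}. It remains to prove existence.

In the local case, we choose norms $\sigma_n\in C^2(\Rd\setminus\{0\})$ converging to $\sigma$, and we put $J_n:=J_{\sigma_n}$. In the nonlocal case, we take an even mollifier $\vartheta$ supported in $B(0,1)$ and put $J_n:=J_{K_n}$, where
\[
K_n(y):=\int_{2/n<|z|<n}n^d\vartheta(n(y-z))\de\mu(z).
\]
Thus
\[
J_n=\frac12\int_{2/n<|z|<n}\int J_{z+w/n}\,\vartheta(w)\de w\de\mu(z),
\]
and $|z+w/n|\le2|z|$ in this integral. In both cases $[J_n]$ is bounded.

Let $u_{0,n}\to u_0$ uniformly, with $u_{0,n}$ Lipschitz and constant on $B(0,R)^c$. By Theorem \ref{thm:known} and Proposition \ref{prop:visc}, there are weak solutions $u_n$ for $J_n$ with these data, constant on $[0,+\infty)\times B(0,R)^c$. They are equibounded and, by Proposition \ref{prop:comp}, equicontinuous. A subsequence converges locally uniformly to a function $u$ with $u(0,\cdot)=u_0$. This function satisfies (i) of Definition \ref{def:weak} with the same $R$.

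We check \eqref{eq:weak} for $E(t)=\{u(t,\cdot)\le c\}$; superlevel sets are handled in the same way. Let $\phi$ be supported in $(0,T)\times\Rd$, with $T<T_E$. Set $\eta_n:=\sup_{[0,T]\times\Rd}|u_n-u|$ and $E_n(t):=\{u_n(t,\cdot)\le c+\eta_n\}$. For $t\le T$,
\[
E(t)\subset E_n(t)\subset\{u(t,\cdot)\le c+2\eta_n\},
\]
so the distances $a_n(t)$ from $E_n(t)$ satisfy $a_n\le a$ and $a_n\to a$ pointwise. Outside $E(t)$ we have $\nabla a_n\to\nabla a$ a.e., by the last remark of Section \ref{sec:J}. On $E(t)$ all these gradients vanish a.e. Hence $a_n(t)\phi(t)\to a(t)\phi(t)$ in $W^{1,1}$. Lemma \ref{lem:usc}, \eqref{eq:Jz}, and Fatou's lemma give
\[
\limsup_nJ_n\big(a_n(t);a_n(t)\phi(t)\big)\le J\big(a(t);a(t)\phi(t)\big).
\]
These quantities are bounded uniformly in $n$ and $t$, so \eqref{eq:weak} passes to the limit.
\end{proof}

\section{Convergence to the local flow}\label{sec:conv}
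We first prove the general estimate, and then specialize it to rescaled kernels.

\begin{proof}[Proof of Theorem \ref{thm:est}]
By the preceding proof, all solutions with datum $u_0$ are constant on $[0,+\infty)\times B(0,R)^c$. Suppose first that $\delta\le1$, and set
\[
\Delta:=N\delta,\qquad\ell:=N\delta^3,
\]
where $N\ge1$ is to be chosen. If $L\ge\Delta/2$ and $\Lambda\le\Delta$, then $\ell/L\le2\delta^2$ and $\Lambda/\ell\le\delta^{-2}$. Since $\ell\ge\delta^3$, conditions \eqref{eq:close} bound the right-hand side of \eqref{eq:nll} by
\[
C\big[2(2M+1)\delta^2+\delta^6\delta^{-4}+\delta^{-2}\delta^4+N\delta^2\big]\le C_1(M+N)\delta^2,
\]
with $C_1=C_1(d)$. We fix $N$ so large that $8TC_1(M+N)\le N^2$.

There is $\delta_0\in(0,1]$, depending on $d$, $N$, and $R$, such that $\ell\le R$ and \eqref{eq:small} hold for $\delta\le\delta_0$. For these $\delta$, Proposition \ref{prop:dyn} applies to $(u^\mu,u^\sigma)$. It also applies to $(u^\sigma,u^\mu)$, because the setting of Section \ref{sec:static} is symmetric in the two sets. We obtain $|u^\mu-u^\sigma|\le\omega(N\delta)$ in $[0,T]\times\Rd$.

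For $\delta>\delta_0$ we use that both solutions take values in $[\min u_0,\max u_0]$, so that $|u^\mu-u^\sigma|\le\omega(2R)\le\omega(2R\delta/\delta_0)$.

Estimate \eqref{eq:holder} is proved in the same way, with \eqref{eq:ll} in place of \eqref{eq:nll} and $\delta^6=\|\tilde\sigma-\sigma\|$.
\end{proof}

\begin{remark}
By \eqref{eq:holder}, $u^\sigma$ is the limit of the viscosity solutions associated with any sequence of smooth norms converging to $\sigma$. For a norm $\sigma$, it is therefore the generalized flow with Euclidean mobility obtained by smooth approximation in \cite{CMNP2}. Theorem \ref{thm:wp} characterizes this flow directly, with no approximation of the mobility.
\end{remark}

The necessity of the moment condition and the uniformity in time both come from a bound on the extinction time.

\begin{lemma}\label{lem:ext}
If $\mu\ne0$, then $u^\mu$ is constant on $[t_\mu,+\infty)\times\Rd$, where
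\[
t_\mu:=CR^2\Big(\int R\wedge|z|\de\mu\Big)^{-1}.
\]
\end{lemma}
\begin{proof}
Let $c_\infty$ be the value of $u_0$ outside $B(0,R)$. Let $E(t)$ be a sublevel set of $u^\mu(t,\cdot)$ at a level $c<c_\infty$, or a superlevel set at a level $c>c_\infty$. It suffices to show that $T_E\le t_\mu$. Note that $E(t)\subset B(0,R)$.

Let $\lambda:=NR$, with $N\ge2$. Take a cutoff function $\phi$ that equals $1$ on $B(0,2\lambda)$, is supported in $B(0,3\lambda)$, and satisfies $|\nabla\phi|\le C/\lambda$. For $t<T_E$, the function $\psi:=a(t)\phi$ satisfies
\[
0\le\psi\le4\lambda,\qquad|D_z\psi|\le C(\lambda\wedge|z|),\qquad\psi\ge\lambda/2\quad\text{on }\{\lambda\le|x|\le2\lambda\}.
\]
Fix $z\ne0$, and put $e:=z/|z|$ and $q(x):=(x+z/2)\cdot e$. Since
\[
|x+z-y|^2-|x-y|^2=2|z|\,(q(x)-y\cdot e),
\]
we have $\Sgn(D_za)=\{\sgn q\}$ wherever $|q|>R$. The slab $\{|q|\le R\}$ meets the support of $D_z\psi$ in a set of measure at most $CR\lambda^{d-1}$. Moreover,
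\[
\int\sgn(q)\,D_z\psi\de x=-2\int_{\{|x\cdot e|<|z|/2\}}\psi\de x\le-2c_d\lambda^d(\lambda\wedge|z|),
\]
with $c_d>0$ because $d\ge2$. Hence
\[
J_z(a;\psi)\le-(2c_d\lambda-CR)\,\lambda^{d-1}(\lambda\wedge|z|)\le-c_d\lambda^d(R\wedge|z|),
\]
provided that $N=N(d)$ is large enough. By \eqref{eq:weak}, the distributional derivative of $t\mapsto\frac12\int a^2\phi\de x$ on $(0,T_E)$ is at least $\frac12c_d\lambda^d\int R\wedge|z|\de\mu$. This function takes values in $[0,C\lambda^{d+2}]$, and the bound on $T_E$ follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:ext}, $u_\ep$ equals the constant $c_\infty$ after the time
\[
t_\ep:=CR^2\Big(\int\frac R\ep\wedge|z|\de\mu\Big)^{-1}.
\]
If the first moment is infinite, then $t_\ep\to0$ by monotone convergence. This proves (iii).

Assume that the first moment is finite. Then $\sigma_{\mu_\ep}=\sigma_\mu$, so the last two conditions in \eqref{eq:close} hold for $\mu_\ep$ with $r=+\infty$ and $\sigma=\sigma_\mu$. The first one reads
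\begin{equation}\label{eq:final}
\int|z|\Big(1\wedge\frac{\ep|z|}{\delta^3}\Big)\de\mu(z)\le\delta^4 .
\end{equation}
For each $\delta>0$, this is true for small $\ep$ by dominated convergence. Theorem \ref{thm:est} thus gives $u_\ep\to u^{\sigma_\mu}$ uniformly on $[0,T]\times\Rd$, for every $T$. Since $t_\ep\le t_1$ for $\ep\le1$, the functions $u_\ep$ and their limit all equal $c_\infty$ after time $t_1$. This proves (i).

Finally, assume \eqref{eq:tail}, and take $\delta:=(M\ep^s)^{1/(4+3s)}$. Then $\ep/\delta^3\le1$, and the left-hand side of \eqref{eq:final} is at most $M\ep^s\delta^{-3s}=\delta^4$. Theorem \ref{thm:est} with $T=t_1$ yields (ii).
\end{proof}

We close with families that are not rescalings of a single kernel.

\begin{corollary}\label{cor:family}
Let $\mu_n$ be kernels such that $\mu_n(\{|z|>\eta\})\to0$ for all $\eta>0$, and $\|\sigma_{\mu_n,1}-\sigma\|\to0$. Then $u^{\mu_n}\to u^\sigma$ uniformly on $[0,T]\times\Rd$, for every $T>0$.
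\end{corollary}
\begin{proof}
Fix $\delta>0$ and take $r=1$. For any $\eta\in(0,1)$, the integral in \eqref{eq:close} is at most $2d\eta\delta^{-3}\|\sigma_{\mu_n,1}\|+\mu_n(\{|z|>\eta\})$. Hence \eqref{eq:close} holds for large $n$, and Theorem \ref{thm:est} applies.
\end{proof}

\begin{example}\label{ex:frac}
Let $\varsigma$ be any finite, nonnegative, even measure on $\Sd$, and let $\sigma(p):=\frac12\int|e\cdot p|\de\varsigma(e)$. We use polar coordinates $z=te$.
\begin{enumerate}
\item The fractional kernels $\mathrm d\mu^s=(1-s)t^{-1-s}\de t\de\varsigma$ satisfy $\sigma_{\mu^s,1}=\sigma$ and $\mu^s(\{|z|>1\})=\frac{1-s}s\varsigma(\Sd)$. For $r=1$ and $\delta\le1$, the integral in \eqref{eq:close} is at most $(1-s)(1+3|\log\delta|)\varsigma(\Sd)$. Hence, for $s$ close to $1$,
\[
\sup_{[0,T]\times\Rd}|u^{\mu^s}-u^\sigma|\le\omega\Big(C\big[(1-s)\,|\log(1-s)|\big]^{1/4}\Big),
\]
with $C=C(d,R,T,\varsigma)$. This quantifies the limits $s\to1$ studied in \cite{CDNP,CGL}, and extends them to singular angular measures.
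\item Let $\mu$ be a kernel with $\mathrm d\mu=t^{-2}\de t\de\varsigma$ for $t>1$. Then the kernels $\mu_\ep/|\log\ep|$ satisfy the hypotheses of Corollary \ref{cor:family} as $\ep\to0$, so their flows converge to $u^\sigma$. This is the regime of \cite{DFM}.
\end{enumerate}
\end{example}

\end{document}
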